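# On certain existence problems for symplectic manifolds with convex boundary

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Ever since the work of Thurston [Th] and Sullivan [S], it has been asked whether a symplectic structure leaves any trace on the homotopy type of a manifold. Ibáñez, Rudyak, Tralle and Ugarte [IRTU] approach this question for closed manifolds by testing which properties of Kähler manifolds survive. On open manifolds Gromov's $h$-principle [Gr] requires only an almost complex structure, but it gives no control at infinity.

Between these cases lie the compact symplectic manifolds with convex boundary. They are the pieces cut out of closed symplectic manifolds by hypersurfaces of contact type, and holomorphic curves constrain them much as they constrain closed manifolds. The exact ones are called *Liouville domains*, and the role of Kähler manifolds is played by Stein domains. If $W$ is a Stein domain of real dimension $2n$, then:

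1. $W$ has the homotopy type of a complex of dimension at most $n$;
2. a product of classes of degrees at most $n-2$ in $H^*(\partial W)$ vanishes if its degree exceeds $n$, see [P];
3. if $\partial W$ is a homotopy $9$-sphere, then it bounds a parallelizable manifold [BCS].

Liouville domains violating (1) were found by McDuff [McD], and later in [Ge1, Mi, MNW, Hu]. These examples come from special homogeneous spaces and hyperbolic dynamical systems. They leave open the general problem.

**Question:** Which almost complex manifolds are Liouville domains, and which almost contact manifolds bound Liouville domains?

For manifolds built from handles of index at most $n$, where $n\ge 3$, the first part was answered by Eliashberg [E]. Building on this, Bowden, Crowley and Stipsicz [BCS] determined which almost contact manifolds bound Stein domains, and found many that do not. Borman, Eliashberg and Murphy [BEM] proved that every almost contact structure is homotopic to a contact structure. However, their structures are overtwisted, and so bound no Liouville domain. To our knowledge, even the existence of a tight contact structure in every almost contact class has been open in dimensions at least five, cf. [BGMZ].

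In this paper we answer the second part of the question completely in these dimensions (Theorem 4.6): *every closed almost contact manifold of dimension at least $5$, connected or not, is the contact boundary of a connected Liouville domain.* In particular, every such manifold carries a tight contact structure in the given class, and is a hypersurface of contact type in a closed symplectic manifold. In dimension three this is false [EH].

For the first part we raise Eliashberg's bound from $n$ to $2n-3$ (Theorem 3.1): *every compact almost complex manifold $W$ of dimension $2n\geq 6$ for which $(W,\partial W)$ is $2$-connected is a Liouville domain.* The diffeomorphism type and the homotopy class of the almost complex structure are both prescribed. We do not know whether the connectivity hypothesis can be dropped. Nor do we settle the existence problem for closed symplectic manifolds.

Both proofs start from the theorem of Eliashberg and Murphy [EM], which produces Liouville cobordisms with an overtwisted concave end. Such an end cannot be filled, and we dispose of it in two ways. In Section 3 we place it in codimension two, where it is harmless. That the size of a neighborhood of an overtwisted submanifold matters goes back to Niederkrüger and Presas [NP], and products with a disc are already used in [EM].

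In Section 4 we cut the end off along an immersed Lagrangian disc, after separating its double points in a branched cover. Symplectic and contact branched covers are treated in [Go, Ge2], and Donaldson hypersurfaces avoiding a given set in [AGM, Gi]. The final reduction to bordism follows the method of [BCS].

## 2. Preliminaries and notation

Contact structures are cooriented. An *almost contact structure* on $Y^{2n-1}$ is a complex structure on $\mathbb R\oplus TY$. A contact structure determines one up to homotopy, and an almost complex structure on a manifold induces one on its boundary.

A *Liouville cobordism* from $Y_-$ to $Y_+$ is a compact cobordism $W$ with a $1$-form $\lambda$ such that $d\lambda$ is symplectic and the vector field dual to $\lambda$ points inwards along $Y_-$ and outwards along $Y_+$. Then $\lambda$ restricts to contact forms on $Y_\pm$. If $Y_-$ is empty, $W$ is a *Liouville domain*. By inserting a piece of a symplectization and rescaling, one can prescribe the contact form on $Y_-$. Hence Liouville cobordisms can be stacked along contactomorphic ends.

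On $\mathbb C$ we put $\lambda_0=\frac12(x\,dy-y\,dx)$ and $\omega_0=d\lambda_0$. We need the following results.

**2.1. Theorem** ([BEM]). *Every almost contact structure on a closed manifold of dimension at least $3$ is homotopic to an overtwisted contact structure.* ∎

**2.2. Theorem** ([EM, Theorem 1.1]). *Let $X$ be a connected cobordism of dimension at least $6$ between non-empty closed contact manifolds, with overtwisted negative end. Let $J$ be an almost complex structure inducing the given structures on the ends. Then $X$ is a Liouville cobordism between these contact manifolds, in the homotopy class of $J$ relative to $\partial X$.* ∎

**2.3. Theorem** ([E]; see [CE, Chapter 13]). *Let $W$ be a cobordism of dimension $2n\ge6$ built from handles of index at most $n$. Let $J$ induce a given contact structure on $\partial_-W$, which may be empty. Then $W$ is a Liouville cobordism with this negative end, in the homotopy class of $J$ relative to $\partial_-W$.* ∎

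The next theorem is the $h$-principle of Casals, Pancholi and Presas for contact embeddings of codimension two; see also [HH].

**2.4. Theorem** ([CPP]). *Let $(Y,\xi)$ be a contact manifold of dimension at least $5$, let $\Gamma\subset Y$ be a closed submanifold of codimension two, and let $\zeta$ be a contact structure on $\Gamma$. Suppose that $\xi|_\Gamma$ is homotopic to an almost contact structure on $TY|_\Gamma$ which restricts to $\zeta$ on $T\Gamma$. Then the inclusion is isotopic to a contact embedding $(\Gamma,\zeta)\to(Y,\xi)$.* ∎

Now let $(\hat X,d\lambda)$ be an exact symplectic manifold with a compatible almost complex structure $J$. For an integer $k$ and a complex function $s$ we put $\nabla s=ds-ik\lambda s$. We write $\partial s$ and $\bar\partial s$ for the complex linear and antilinear parts of $\nabla s$. Norms refer to the fixed metric defined by $J$.

**2.5. Theorem** ([D, A, Mo]). *Let $X\subset\hat X$ be a compact domain and $Y\subset X$ a closed hypersurface, and put $\xi=TY\cap JTY$. There are constants $K,\eta>0$ and, for all large $k$, functions $s_k$ such that on $X$:*

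(i) $|s_k|\le K$, $\ |\nabla s_k|\le K\sqrt k$, $\ |\nabla^2s_k|\le Kk$, $\ |\bar\partial s_k|\le K$;

(ii) $|\nabla s_k|\ge\eta\sqrt k$ *wherever* $|s_k|<\eta$;

(iii) $\big|\nabla s_k|_\xi\big|\ge\eta\sqrt k$ *at the points of $Y$ where* $|s_k|<\eta$. ∎

Mohsen's relative transversality theorem [Mo, §1] does not require the ambient manifold to be compact. Applied to a closed submanifold of $\hat X\times\mathbb C$ containing $X\times0$ as a domain, it gives (i) and (ii). A further perturbation, small enough to preserve (ii), gives (iii) by [Mo, §2.2].

**2.6. Recollection.** Let $n\ge3$.

(i) If $W$ is a $2n$-dimensional cobordism and $(W,\partial_+W)$ is $2$-connected, then $W$ is built on $\partial_-W$ from handles of index at most $2n-3$ [W1].

(ii) Let $S$ be the contact $(2n-1)$-sphere given by the open book with page $DT^*S^{n-1}$ and monodromy the inverse Dehn twist. It is overtwisted [CMP]. Attach a Weinstein handle along the zero section $\ell$ of a page. This gives a cobordism $H$ from $S$ to the open book $S'$ with trivial monodromy. The contact manifold $S'$ bounds the Liouville domain $DT^*S^{n-1}\times D^2$.

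(iii) Let $X^{2n}$ be a Liouville cobordism. Suppose that a parametrized Legendrian sphere in $\partial_-X$ bounds a formal Lagrangian disc, that is, a map $D^n\to X$ covered by a Lagrangian monomorphism which is cylindrical near the boundary. Then it bounds an immersed Lagrangian disc which is cylindrical near $\partial_-X$. This is the relative Gromov–Lees theorem [Gr, EMi]. Its cohomological condition is vacuous because $H^2(D^n,\partial D^n)=0$.

(iv) Let $L\subset X$ be a finite union of such discs, with disjoint boundaries and only transverse double points. Then $\partial_-X\cup L$ has a regular neighborhood $C$ which is a Liouville cobordism for some other primitive $\lambda'$ of the symplectic form.

This is the usual plumbing construction. One surrounds each double point by a Darboux ball in which both sheets are linear. To these balls and a collar of $\partial_-X$ one attaches a thin cotangent disc bundle of the rest of $L$. If $L$ is one embedded disc, then $C$ is a Weinstein handle cobordism along $\partial L$ [We].

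## 3. Liouville structures on a given manifold

**3.1. Theorem.** *Let $W$ be a compact cobordism of dimension $2n\ge6$ such that $(W,\partial_+W)$ is $2$-connected. Let $\xi$ be a contact structure on $\partial_-W$, which may be empty, and let $J$ be an almost complex structure on $W$ inducing $\xi$. Then $W$ is a Liouville cobordism with negative end $(\partial_-W,\xi)$, in the homotopy class of $J$ relative to $\partial_-W$.*

*Proof.* By 2.6(i) and induction, we may assume that $W$ is obtained from a collar of $Y=\partial_-W$ by attaching one handle of index $j\le2n-3$. By 2.3 we may assume that $j>n$. In particular, $n\ge4$.

We use the fibration
$$
SO(2n-2)/U(n-1)\to SO(2n)/U(n)\to S^{2n-2}
$$
in the following form.

$(*)$ Let $E$ be an oriented bundle of rank $2n-2$ over a complex $A$, and suppose that the cells outside a subcomplex $A'$ have dimension at most $2n-3$. A complex structure on $E\oplus\mathbb C$ which induces the given orientation and has the form $J_E\oplus i$ over $A'$ is homotopic, relative to $A'$, to one of this form over $A$.

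### The handle as a product with a disc

Put $m=2n-2-j\ge1$. The attaching region is $S^{j-1}\times D^{m+2}\subset Y$. The standard embedding $S^m\times D^2\subset D^{m+2}$ gives
$$
\Gamma\times D^2\subset Y,\qquad \Gamma=S^{j-1}\times S^m .
$$
Choose a disc $D^m\subset S^m$. Let $N$ be the $(2n-2)$-dimensional cobordism obtained from a collar of $\Gamma$ by attaching a $j$-handle along $S^{j-1}\times D^m$. It is connected, and $\partial_+N=S^{2n-3}$.

The set $D^m\times D^2$ is just a smaller ball in $D^{m+2}$. Hence, after smoothing corners,
$$
W\cong (Y\times[-1,0])\ \cup_{\Gamma\times D^2}\ (N\times D^2).
$$
The radius of $D^2$ is immaterial here. We orient $N$ so that $N\times D^2$ has the orientation of $W$.

### An overtwisted submanifold

Apply $(*)$ with $A=\Gamma$, $A'=\emptyset$ and $E=\mathbb R\oplus T\Gamma$. We find that $\xi|_\Gamma$ is homotopic to $\zeta\oplus i$ for an almost contact structure $\zeta$ on $\Gamma$. By 2.1 we may take $\zeta$ to be an overtwisted contact structure.

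By 2.4, after an isotopy of the attaching map, $(\Gamma,\zeta)$ is a contact submanifold of $(Y,\xi)$. Fix a contact form $\alpha$ for $\zeta$. The normal bundle has rank two, so its given framing is homotopic to a symplectic one. By the contact neighborhood theorem, we may therefore assume that $\xi$ has a contact form $\beta$ with
$$
\beta=\alpha+\lambda_0\quad\text{on }\Gamma\times D^2_{2\varepsilon}
$$
for some $\varepsilon>0$. We have no lower bound for $\varepsilon$, and none is needed.

### The Liouville form on $N$

Homotope $J$, relative to $\partial_-W$, so that it is cylindrical on $Y\times[-1,0]$ and splits as a sum along $\Gamma\times D^2_\varepsilon$. The pair $(N,\Gamma)$ has a single relative cell, of dimension $j\le2n-3$. By $(*)$ we can further arrange that $J=J_N\oplus i$ on $N\times D^2_\varepsilon$, where $J_N$ induces $\zeta$ on $\Gamma$.

By 2.1 we may assume that $J_N$ induces a contact structure on $\partial_+N$. Since $\dim N\ge6$, Theorem 2.2 applies. It gives a Liouville cobordism structure $\lambda_N$ with $\lambda_N|_\Gamma=\alpha$, in the homotopy class of $J_N$ relative to $\Gamma$.

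### Gluing

Put the form $e^t\beta$ on $Y\times[-1,0]$, and the form $\lambda_N+\lambda_0$ on $N\times D^2_\varepsilon$. In a collar of $\Gamma$ in $N$ we have $\lambda_N=e^t\alpha$. The map
$$
(t,x,z)\mapsto(t,x,e^{-t/2}z)
$$
pulls $e^t(\alpha+\lambda_0)$ back to $e^t\alpha+\lambda_0$. So the two pieces glue to a domain with corners in an exact symplectic manifold.

The Liouville field is $\partial_t$ on the first piece. On the second it is the sum of the Liouville field of $N$ and half the radial field. It therefore points outwards along each of the three upper faces
$$
\big(Y\setminus(\Gamma\times \operatorname{int}D^2_\varepsilon)\big)\times0,\qquad N\times\partial D^2_\varepsilon,\qquad \partial_+N\times D^2_\varepsilon .
$$
The corners can thus be smoothed with the field remaining outwardly transverse. This makes $W$ a Liouville cobordism. Its almost complex structure is cylindrical on the first piece and homotopic to $J_N\oplus i$ on the second, relative to their intersection. Hence it is homotopic to $J$ relative to $\partial_-W$. ∎

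**3.2. Corollary.** *Let $n\ge3$. The following manifolds are Liouville domains, in any homotopy class of almost complex structures they admit:*

(i) *$F\times D^2$, for every compact connected $(2n-2)$-manifold $F$ with non-empty boundary;*

(ii) *the complement of an open ball in any closed $2$-connected $2n$-manifold.*

*Proof.* In case (i) there is a handle decomposition with indices at most $2n-3$. In case (ii) both the manifold and its boundary are $2$-connected. In both cases the pair formed with the boundary is $2$-connected, so 3.1 applies. ∎

**3.3. Remark.** By 3.2(i), $Q\times D^3$ is a Liouville domain for every closed almost contact manifold $Q^{2n-3}$. For $n\ge4$, taking $Q$ to be a torus violates both (1) and (2). By 3.2(ii), $S^j\times S^{2n-j}$ minus a ball is a Liouville domain whenever $3\le j\le n$.

## 4. Fillable contact manifolds

Throughout this section $n\ge3$. Let $(X,\lambda)$ be a $2n$-dimensional Liouville cobordism from $Y_-$ to $Y$. Put $\omega=d\lambda$ and $\alpha=\lambda|_Y$.

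**4.1. Definition.** A function $s:X\to\mathbb C$ is *positive* if it has no zeros on $Y_-$, and
$$
i\,ds\wedge d\bar s\wedge\omega^{n-1}>0\ \text{ on } s^{-1}(0),\qquad
i\,ds\wedge d\bar s\wedge\alpha\wedge d\alpha^{n-2}>0\ \text{ on } s^{-1}(0)\cap Y .
$$

We first construct positive functions which avoid a given convex region and wind around it in a prescribed way.

**4.2. Lemma.** *Let $C\subset X\setminus Y$ be a compact domain containing a neighborhood of $Y_-$, and put $\Sigma=\partial C\setminus Y_-$. Suppose that near $C$ the form $\omega$ has a primitive $\lambda'$ whose Liouville field points out of $C$ along $\Sigma$. Then for every $q\ge2$ and $\kappa\in H^1(C;\mathbb Z)$ there is a positive function $s$, without zeros on $C$, such that the class of $s/|s|:C\to S^1$ is congruent to $\kappa$ modulo $q$.*

*Proof.* Use the flow of $\lambda'$ to enlarge $C$ to
$$
C^+=C\cup(\Sigma\times[1,1+2a]),
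$$
with $\lambda'=\rho\beta$ on the collar. Here $\rho$ is the collar coordinate and $\beta=\lambda'|_\Sigma$. Extend $\rho$ smoothly over $C$ with $\rho\le1$, and put $\rho_0=1+a$.

Choose a compatible $J$ which preserves $\ker\alpha$ along $Y$ and is cylindrical on the collar. Thus, on the collar, $J$ preserves $\xi=\ker\beta\cap\ker d\rho$, and $d\rho+i\lambda'$ has type $(1,0)$. Take $s_k$ from 2.5, applied to the hypersurface $Y\sqcup\{\rho=\rho_0\}$. Below, $O(\cdot)$ refers to $k\to\infty$.

The coset $\kappa+qH^1(C;\mathbb Z)$ is cocompact in $H^1(C;\mathbb R)$. Hence there are closed $1$-forms $\theta_k$ on $C^+$, bounded independently of $k$, and maps $g_k:C^+\to S^1$ with class in this coset, such that
$$
g_k^{-1}dg_k=i\big(k(\lambda-\lambda')+\theta_k\big).
$$
Put $\sigma=g_k\,e^{-k(\rho-\rho_0)}$. Then
$$
\nabla\sigma=\big(-k(d\rho+i\lambda')+i\theta_k\big)\sigma .
$$
So on the collar, for some constant $c>0$ and all large $k$,
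$$
|\bar\partial\sigma|=O(|\sigma|),\qquad \big|\nabla\sigma|_\xi\big|=O(|\sigma|),\qquad |\nabla\sigma|\ge ck|\sigma|.
$$
Let $\chi$ be a cut-off function equal to $1$ for $\rho\le1+\frac32a$ and to $0$ near $\rho=1+2a$. Define
$$
s=s_k+\chi\sigma .
$$
We claim that $s$ has the required properties when $k$ is large. We consider three regions.

*The region $\rho\le\rho_0-k^{-3/4}$.* Here $|\sigma|\ge e^{k^{1/4}}>K$. So $s$ has no zeros, and $s/|s|$ is homotopic to $g_k$. This region contains $C$.

*The region $\rho\ge\rho_0+k^{-3/4}$, together with $X\setminus C^+$.* Here $\chi\sigma$ and $\nabla(\chi\sigma)$ are $O(ke^{-k^{1/4}})$. At a zero of $s$ we therefore have $|s_k|<\eta$, and so $|\nabla s|\ge\frac12\eta\sqrt k$ and $|\bar\partial s|=O(1)$. On $Y$ we have $s=s_k$, and the same estimates hold for the restriction to $\ker\alpha$.

*The slab $|\rho-\rho_0|\le k^{-3/4}$.* By 2.5(i), across this slab $|s_k|$ varies by $O(k^{-1/4})$ and $\big|\nabla s_k|_\xi\big|$ varies by $O(k^{1/4})$. Hence 2.5(iii) holds throughout the slab with $\eta/2$ in place of $\eta$. At a zero of $s$ we have $|\sigma|=|s_k|\le K$, so $|\bar\partial s|=O(1)$. If $|\sigma|\ge\eta/2$, then
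$$
|\nabla s|\ge \tfrac12c\eta k-K\sqrt k .
$$
If $|\sigma|<\eta/2$, then
$$
|\nabla s|\ge\big|\nabla s_k|_\xi\big|-\big|\nabla\sigma|_\xi\big|\ge\tfrac12\eta\sqrt k-O(1).
$$

Thus $|\bar\partial s|<|\partial s|$ at every zero of $s$, and likewise on $\ker\alpha$ at every zero in $Y$. Since $\nabla s=ds$ at a zero, these are the two inequalities of 4.1. ∎

Let $Y$ be an almost contact manifold, and let $s:Y\to\mathbb C$ have $0$ as a regular value. We put
$$
Y_q(s)=\{(y,w)\in Y\times\mathbb C:\ w^q=s(y)\}.
$$
The differential of $w^q-s$ frames the normal bundle of $Y_q(s)$. So its stable tangent bundle is identified with the pullback of that of $Y$. We give $Y_q(s)$ the resulting stable complex structure.

**4.3. Lemma.** *Let $s$ be positive and without zeros on $C$, where $C$ is as in 4.2. Put*
$$
X_q=\{w^q=s\}\subset X\times\mathbb C,
$$
*with projection $p:X_q\to X$. Then $X_q$ is a Liouville cobordism from $p^{-1}(Y_-)$ to $Y_q(s)$, with a form equal to $p^*\lambda$ near $p^{-1}(C)$. The contact structure on $Y_q(s)$ induces the stable complex structure defined above.*

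*Proof.* For $\delta>0$ put $\Lambda=\lambda+\delta\lambda_0$, $\Omega=d\Lambda$ and $F=w^q-s$. On $X\times\mathbb C$ we have
$$
\tfrac i2dF\wedge d\bar F\wedge\Omega^n=\Big(q^2|w|^{2q-2}\omega^n+n\delta\,\tfrac i2ds\wedge d\bar s\wedge\omega^{n-1}\Big)\wedge\omega_0 .
$$
On $Y\times\mathbb C$ we have
$$
\tfrac i2dF\wedge d\bar F\wedge\Lambda\wedge\Omega^{n-1}
=\Big(q^2|w|^{2q-2}\alpha\wedge d\alpha^{n-1}+\delta\big[(n-1)\tfrac i2ds\wedge d\bar s\wedge\alpha\wedge d\alpha^{n-2}+O(|w|^q)\big]\Big)\wedge\omega_0,
$$
where the error term is independent of $\delta$.

Restrict attention to points with $F=0$. In a fixed neighborhood of $w=0$, the coefficient of $\delta$ in each formula is positive by 4.1. Outside this neighborhood the first term is bounded below. So both forms are positive for small $\delta$.

The first inequality says that $X_q$ is a symplectic submanifold whose symplectic normal bundle is positively framed by $dF$. Hence $TX_q\oplus\mathbb C\cong p^*TX\oplus\mathbb C$ as complex bundles, which gives the last assertion. The second inequality says that the Liouville field of $\Lambda|_{X_q}$ points outwards along $Y_q(s)$.

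Finally, replace $\delta\lambda_0$ by $\delta\psi\lambda_0$, where the function $\psi$ on $X$ is $0$ near $C$ and $1$ near $Y\cup s^{-1}(0)$. The change takes place over a compact set on which $p$ is unbranched. So the form remains a Liouville form for small $\delta$. ∎

We also need to pass from stable to unstable complex structures.

**4.4. Lemma.** *Let $V^{2n}$ be a compact connected stably complex manifold. Suppose that $\partial V$ has an almost contact structure inducing the restricted stable structure. After interior connected sums with $2$-connected manifolds, $V$ has an almost complex structure inducing the given almost contact structure.*

*Proof.* The map $SO(2n)/U(n)\to SO/U$ is $(2n-1)$-connected. So the required structure exists outside an interior ball. If $n=3$ it extends over the ball, since $\pi_5(SO(6)/U(3))=\pi_5(\mathbb CP^3)=0$.

Let $n\ge4$. The space $U/U(n)$ is $2n$-connected. Hence the complex bundle $TV|_{\partial V}$ extends to a complex bundle $E$ of rank $n$ which is stably isomorphic to $TV$ relative to $\partial V$.

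The only obstruction to destabilizing this real isomorphism lies in
$$
H^{2n}\big(V,\partial V;\pi_{2n}(SO/SO(2n))\big)=\mathbb Z.
$$
Up to sign, it is half the difference of the Euler numbers of $E$ and $TV$, taken relative to the outward normal. A connected sum with a stably framed $S^j\times S^{2n-j}$ leaves the first number unchanged, and changes the second by $2(-1)^j$. Using $j=3$ and $j=4$, we can make them equal. ∎

The next proposition is the main step.

**4.5. Proposition.** *Let $Y^{2n-1}$ be a non-empty closed almost contact manifold, and let $q\ge2$. There are a function $s:Y\to\mathbb C$ and a Liouville domain $W_q$ with $\partial W_q=Y_q(s)$ as stably complex manifolds. Moreover, each component of $W_q$ has boundary over every component of $Y$.*

*Proof.* By 2.1 we may assume that $Y$ is contact. Let $S$, $S'$, $\ell$ and $H$ be as in 2.6(ii). Odd-dimensional complex bordism vanishes, by the theorem of Milnor and Novikov. So 4.4 gives a connected almost complex cobordism from $S'$ to $Y$. Stack it on $H$ and apply 2.2. We obtain a connected Liouville cobordism $X$ from $S$ to $Y$.

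The core of the handle of $H$ is Lagrangian for the original almost symplectic structure. The homotopy in 2.2 is fixed on the boundary, so $\ell$ bounds a formal Lagrangian disc in $X$. The same holds for $q$ disjoint Reeb push-offs $\ell_b$ of $\ell$, indexed by $b\in\mathbb Z/q$.

By 2.6(iii) there are Lagrangian immersions of discs $D_b$ bounded by the $\ell_b$. After a small perturbation, the union $L$ of their images has only transverse double points. Let $C$ be the neighborhood of $S\cup L$ given by 2.6(iv).

The complex $A=S\cup\bigsqcup_bD_b$ is simply connected. Up to homotopy, $C$ is obtained from $A$ by identifying one pair of points $(x_\nu,y_\nu)$ for each double point. Thus a class $\kappa\in H^1(C;\mathbb Z)$ is an arbitrary collection of integers $\kappa_\nu$. The associated cyclic $q$-fold cover is obtained from $A\times\mathbb Z/q$ by the identifications
$$
(x_\nu,c)\sim(y_\nu,c+\kappa_\nu),\qquad c\in\mathbb Z/q .
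$$
If $x_\nu\in D_b$ and $y_\nu\in D_{b'}$, choose $\kappa_\nu$ so that
$$
b+\kappa_\nu\not\equiv b'\pmod q .
$$
This is possible since $q\ge2$. With this choice, the discs $D_b\times\{b\}$ are *embedded and pairwise disjoint* in the cover. The boundary of $D_b\times\{b\}$ lies on the $b$-th copy $S_b$ of $S$.

Apply 4.2 to $C$ and $\kappa$, and then apply 4.3. Over $C$, the map $X_q\to X$ is the cover just described. So $X_q$ is a Liouville cobordism from $\bigsqcup_bS_b$ to $Y_q(s)$. It contains disjoint embedded Lagrangian discs $L_b$, with $\partial L_b=\ell_b\subset S_b$.

By 2.6(iv), the sets $S_b\cup L_b$ have disjoint neighborhoods $C_b$ which are Weinstein handle cobordisms from $S$ to $S'$, for suitable primitives. Each $C_b$ is simply connected, so its primitive differs from that of $X_q$ by an exact form. Subtracting the differential of a cut-off function, we make the two primitives agree near $C_b$.

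Now remove the $C_b$. What remains is a Liouville cobordism from $q$ copies of $S'$ to $Y_q(s)$. Fill each copy with $DT^*S^{n-1}\times D^2$ to obtain $W_q$.

Every component of $X_q$ maps onto $X$, and removing the $C_b$ does not disconnect it. This proves the last assertion. ∎

**4.6. Theorem.** *Let $Y$ be a non-empty closed almost contact manifold of dimension $2n-1\ge5$, not necessarily connected. There is a connected Liouville domain with boundary $Y$ whose contact structure is homotopic to the given almost contact structure.*

*Proof.* Let $\tau$ be the complex bundle $\mathbb R\oplus TY$. Consider bordism of manifolds $Q$ equipped with a map $f:Q\to Y$ and a stable isomorphism $TQ\cong f^*\tau$. Such manifolds are stably complex. Let $[Y]$ be the class of the identity map.

The class $-[Y]$ is represented by a copy $\bar Y$ of $Y$, with the stable isomorphism changed by a reflection in a trivial summand. The stable complex structure of $\bar Y$ comes from an almost contact structure, because $SO(2n)/U(n)\to SO/U$ is $(2n-1)$-connected.

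A generic homotopy from $s$ to the constant function $1$ gives a framed cobordism in $Y\times\mathbb C\times[0,1]$ from $Y_q(s)$ to $q$ copies of $Y$. Therefore $[Y_q(s)]=q[Y]$.

Apply 4.5 to $Y$ with $q=3$, and to $\bar Y$ with $q=2$. Let $W'$ be the disjoint union of the two resulting Liouville domains. Then
$$
[\partial W']=3[Y]-2[Y]=[Y].
$$
So there is a cobordism $V$ from $\partial W'$ to $Y$, with a retraction $r:V\to Y$ and a stable isomorphism $TV\cong r^*\tau$. Its stable complex structure restricts to that of the contact structure on $\partial W'$, and to the given one on $Y$.

Since $\dim V\ge6$, interior surgery on spheres of dimension at most $2$ makes $r$ a $3$-connected map [W2, Theorem 1.2]. The inclusion $Y\subset V$ is a right inverse of $r$. It therefore induces a bijection on components and isomorphisms on $\pi_1$ and $\pi_2$. In particular, $(V,Y)$ is $2$-connected.

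Apply 4.4 to each component of $V$. The pair remains $2$-connected, and $V$ acquires an almost complex structure inducing the prescribed structures on both ends. By 3.1, $V$ is a Liouville cobordism from the contact manifold $\partial W'$ to a contact structure on $Y$ in the given homotopy class.

Hence $W'\cup V$ is the required Liouville domain. It is connected because, by the last assertion of 4.5, every component of $W'$ meets every component of $V$. ∎

**4.7. Corollary.** *Every almost contact structure on a closed manifold $Y$ of dimension at least $5$ is homotopic to a tight contact structure. With this structure, $Y$ is a hypersurface of contact type in a closed symplectic manifold.*

*Proof.* The boundary of a Liouville domain is not overtwisted [BEM]. Every closed contact manifold has a symplectic cap [CoE, La]. Glue a cap to the domain of 4.6. ∎

**4.8. Remark.** Homotopy spheres are stably parallelizable, so those of odd dimension are almost contact. By 4.6, in dimensions at least $5$ all of them bound Liouville domains. Thus (3) fails too. More generally, in these dimensions a manifold that bounds a Liouville domain need have no topological property beyond the existence of an almost contact structure.
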